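\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathbb V}\newcommand{\PP}{\mathcal P}
\newcommand{\RG}{R\Gamma}\newcommand{\mm}{\mathbf m}
\newcommand{\ot}{\otimes}\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}

\title[The Koszul property for rank two theta functions]
{The Koszul Property for Rank Two Theta Functions of Odd Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
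\maketitle

\noindent{\bf Abstract.} We prove that the ring of generalized theta functions on the moduli space of stable rank 2 bundles with fixed odd determinant is a Koszul algebra, for every smooth complex curve of genus at least 2. In particular, the theta embedding is projectively normal and its ideal is generated by quadrics.

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\ge2$, let $\Lambda$ be a line bundle of odd degree on $C$, and let $M$ be the moduli space of stable rank 2 bundles with determinant $\Lambda$. The Picard group of the Fano manifold $M$ has an ample generator $\Theta$ \cite{Ra}. The Verlinde formula gives the Hilbert function of the ring
\[R=\bigoplus_{n\ge0}R_n,\qquad R_n=H^0(M,\Theta^n),\]
but does not determine its generators, relations or higher syzygies. We prove that $R$ is a Koszul algebra for \emph{every} curve $C$, that is,
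\[\Tor^R_p(\C,\C)_n=0\qquad\text{whenever }p\ne n.\]
This is a non-abelian counterpart of Kempf's theorem \cite{Ke} on the fourth and higher powers of an ample line bundle on an abelian variety.

When $g=2$ the result is classical, since $M$ is an intersection of two quadrics in $\mathbb P^5$ \cite{Ne}. In higher genus, Beauville \cite{B2} described $R_1$ in terms of odd theta characteristics, Oxbury and Pauly \cite{OP} studied $R_2$ by means of Prym varieties, and Brivio and Verra \cite{BV} showed that $\Theta$ is very ample. For a \emph{generic} curve, Abe \cite{Ab} proved projective normality of rank 2 moduli, and Manon \cite{M1,M2} obtained degree bounds and Koszul properties for rings of $SL_2$ conformal blocks. Their arguments specialize to a nodal curve and then use semicontinuity, so they do not decide the question for a given smooth curve. We keep $C$ fixed throughout.

On the stack of all bundles with determinant $\Lambda$, the line bundle $\Theta$ has a square root $L$. Although $L$ has no cohomology, its twists by tautological bundles do. In \S2 we use Hecke transforms to identify the twisted spaces with theta functions of order two, and we split a tensor product of two of them into lines.

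In \S3 the diagonal of the stack is presented as the zero locus of the quadratic equation $\det\varphi=1$. The resulting Koszul complex has graded pieces that live on the symmetric powers of $C$. The same symmetric powers and tautological bundles occur in the semiorthogonal decompositions of Tevelev--Torres \cite{TT} and Xu--Yau \cite{XY,Xu}.

These calculations are combined in \S4 to filter the bar complex of $R$. The pieces are indexed by sequences $m_1,\ldots,m_{2n-1}$, much as in the quasi-particle formulae of Feigin and Stoyanovsky \cite{FS}. Because $\deg\Lambda$ is odd, neighbouring terms of such a sequence have opposite parity. Each local maximum then imposes a condition on the zeros of a holomorphic differential, and the residue theorem bounds the codimension of these conditions on any curve. The bound is exactly the one that the Koszul property requires. The parity is essential to the argument, and we make no claim for determinants of even degree.

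\section{Hecke transforms}

We write $K$ for the canonical bundle of $C$, and denote products of line bundles by juxtaposition. For a family $V$ of bundles on $C$, set $\lambda(V)=\det\RG(C,V)^{-1}$. If $\chi(V)=0$, this has a canonical section $\vartheta(V)$ vanishing where $H^0(V)\ne0$.

Let $T$ be a smooth variety and $N$ a line bundle on $C\times T$ of degree $d$ along $C$. Let $\B_N\to T$ be the smooth stack of rank 2 bundles $E$ with an isomorphism $\det E\cong N$, put $L=\lambda(E)$, and let $\VV(N)$ be the derived direct image of $L$ on $T$. For any family $A$ of line bundles one has \cite{De}
\begin{equation}\label{del}
\lambda(E\ot A)\cong L\ot\PP(N),\qquad
\PP(N)=\lambda(A)\lambda(AN)\lambda(N)^{-1}.
\end{equation}

\begin{theo}[\cite{B1,T1}]\label{one}
If $d$ is odd, then $\VV(N)=0$. If $d$ is even, then $\VV(N)$ is a vector bundle of rank $2^g$ in degree $0$, whose formation commutes with base change. In that case, let $A$ be a Poincar\'e bundle for $J=\Pic^{g-1-d/2}(C)$. The section $\vartheta(E\ot A)$ identifies $\VV(N)^\vee$ with the direct image of $\PP(N)$ under $J\times T\to T$.
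\end{theo}

\noindent The odd case holds because the automorphism $-1$ of $E$ acts on $L$ by $(-1)^d$. In the even case with $T$ a point, the duality is due to Beauville and the vanishing of higher cohomology to Teleman. The relative statement follows from \eqref{del}, since \'etale locally on $T$ the family $N$ is a constant line bundle times a square. From now on $\B=\B_\Lambda$. The stable locus of $\B$ is a $\mu_2$-gerbe over $M$, on which $\Theta$ pulls back to $L^2$.

Let $\pi\colon C^m\to C_m$ be the quotient by the symmetric group, and let $D$ denote the universal divisor of degree $m$. For a family $V$ of bundles, the invariant and anti-invariant parts of $\pi_*V^{\boxtimes m}$ are vector bundles on $C_m$, which we call $F_m(V)$ and $W_m(V)$. Over the symmetric power of an affine open subset $C^\circ$, their sections are $\Sym^mH^0(C^\circ,V)$ and $\ext^mH^0(C^\circ,V)$. Duality for the finite flat map $\pi$ gives
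\begin{equation}\label{dual}
F_m(V^\vee)^\vee\cong W_m(V)\ot W_m(\OO)^{-1}.
\end{equation}
If $X$ is a fixed line bundle on $C$, then $W_m(V\ot X)\cong W_m(V)\ot F_m(X)$, and
\begin{equation}\label{line}
W_m(X)\cong\det H^0(X|_D)\cong\lambda(X(-D)),\qquad
\RG(C_m,W_m(X))\cong\ext^m\RG(C,X).
\end{equation}
Powers of complexes are always taken in the graded sense.

Now let $V$ be a rank 2 bundle on $C\times S$, with $S$ smooth. Let $\Quot^\ell(V)$ parametrize subsheaves $V'\subset V$ of colength $\ell$. Taking the divisor $D'$ of $\det V'\to\det V$ defines
\[\rho\colon\Quot^\ell(V)\longrightarrow S\times C_\ell,\]
and $V(-D')\subset V'$. The next lemma is close to known calculations on Quot schemes \cite{MN}; we prove the relative form that we need.

\begin{lemma}\label{hecke}
The map $\rho$ is flat, and there are natural isomorphisms
\[\mathrm{(a)}\quad W_\ell(V)\cong R\rho_*\det H^0(V/V'),\qquad
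\mathrm{(b)}\quad W_m(V(-D'))\cong R\rho_*W_m(V'),\]
the second on $S\times C_\ell\times C_m$ for any $m\ge0$.
\end{lemma}

\begin{proof}
Flags $V=V_0\supset V_1\supset\cdots\supset V_\ell$ with quotients of length one, supported at $x_1,\ldots,x_\ell$, form a tower of $\mathbb P^1$-bundles $\mathrm{Fl}\to S\times C^\ell$. The map $f\colon\mathrm{Fl}\to\Quot^\ell(V)$ is proper, surjective and generically finite, between smooth varieties. Hence $\rho$ has fibres of dimension $\ell$ and is flat, and $\OO$ is a direct summand of $Rf_*\OO$. The vanishing of higher direct images may therefore be checked on $\mathrm{Fl}$.

(a) On a fibre of $\mathrm{Fl}\to S\times C^\ell$, the line bundle $\xi=\det H^0(V/V_\ell)$ is the product of the relative $\OO(1)$'s. The determinants of the $V_i$ are constant along the fibre, so its canonical bundle is $\xi^{-2}$. Moreover $\xi$ is globally generated, because $V/V_\ell$ is a quotient of $V|_{D'}$, and it has degree $\ell!$, as one sees by making the $x_i$ distinct. Kawamata--Viehweg vanishing shows that $\xi$ has no higher cohomology. Thus the right-hand side of (a) is a vector bundle.

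Reduction of sections modulo $V'$ maps $W_\ell(V)$ to this bundle, isomorphically where $D'$ is reduced. It remains to check a general point of the discriminant, and so to take $\ell=2$ and $D'=\{z^2=0\}$. Let $e_1,e_2$ be a local frame of $V$. Then $W_2(V)$ has the local basis
\[e_1\wedge e_2,\quad e_1\wedge ze_1,\quad
e_1\wedge ze_2+e_2\wedge ze_1,\quad e_2\wedge ze_2.\]
On the quotients $V\to\C[z]/(z^2)$ given by $e_1\mapsto1$, $e_2\mapsto a+bz$, these become the functions $b,\,1,\,2a,\,a^2$, which are linearly independent.

(b) On the last $\mathbb P^1$-bundle of the tower, $V_\ell/V_{\ell-1}(-x_\ell)$ is a relative $\OO(-1)$ placed at $x_\ell$. Taking exterior powers of sections shows that $W_m(V_\ell)/W_m(V_{\ell-1}(-x_\ell))$ is the product of $\OO(-1)$ with a pullback. Its derived direct image is zero. Descending the tower in this way, we find that $R(\rho f)_*W_m(V_\ell)=\pi_*\pi^*W_m(V(-D'))$, where now $\pi\colon C^\ell\to C_\ell$. Sections coming from $\Quot^\ell(V)$ are invariant under permutations of the $x_i$, so they lie in $W_m(V(-D'))$. Conversely, $V(-D')\subset V'$ shows that all such sections occur.
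\end{proof}

\noindent The maps in the lemma are canonical, so it also applies when $S$ is a smooth stack.

\begin{prop}\label{vertex}
The derived direct image of $L\ot W_m(E)\ot W_\ell(E)$ under $\B\times C_m\times C_\ell\to C_m\times C_\ell$ is $\VV(\Lambda(-D-D'))$.
\end{prop}

\begin{proof}
Let $\mathcal Y$ be the stack of inclusions $E'\subset E$ of colength $\ell$ with $E\in\B$. Since $\lambda(E')=\lambda(E)\det H^0(E/E')$, Lemma \ref{hecke}(a) allows us to compute instead the direct image of $\lambda(E')\ot W_m(E)$ from $\mathcal Y\times C_m$.

Project $\mathcal Y$ to the stack $\B'=\B_{\Lambda(-D')}$ over $C_\ell$. In rank 2, taking adjugates exchanges inclusions $E'\subset E$ and inclusions $E\subset E'(D')$, both with determinant divisor $D'$. Thus $\mathcal Y\to\B'$ is the flat map $\rho$ for $V=E'(D')$, restricted to the graph of $\B'\to C_\ell$. By Lemma \ref{hecke}(b) and base change, we are left with $\lambda(E')\ot W_m(E')$ on $\B'\times C_m$. The same argument over the base $C_\ell$, with $(0,m)$ in place of $(m,\ell)$, removes the remaining factor.
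\end{proof}

Two of these bundles become a sum of line bundles when multiplied together. This is a form of the classical addition formula for theta functions \cite{Mu1}.

\begin{prop}\label{split}
Fix effective divisors $D_-,D_+$, possibly zero, such that $m+\deg D_\pm$ are both odd. Then on $C_m$,
\[\VV(\Lambda(-D_--D))\ot\VV(\Lambda(-D-D_+))\cong
\bigoplus_{c}W_m(\Lambda c^{-1}),\]
where $c$ runs over the $2^{2g}$ square roots of $K(D_-+D_+)$.
\end{prop}

\begin{proof}
Put $N_\pm=\Lambda(-D_\pm-D)$, and let $J_\pm$ and $A_\pm$ be as in Theorem \ref{one}. On $J_-\times J_+\times C_m$ consider
\[s_c=\vartheta\big(A_-A_+\Lambda c^{-1}(-D)\big)\;
\vartheta\big(A_-A_+^{-1}c(-D_-)\big);\]
both arguments have degree $g-1$. As a function of $A_-$, this is $\vartheta(A_-\ot E)$ for a split bundle $E$ of determinant $N_-$. By Serre duality in the second factor, as a function of $A_+$ it is $\vartheta(A_+\ot E)$ for a split bundle of determinant $\Lambda Kc^{-2}(D_--D)=N_+$. By \eqref{del} and the see-saw principle, $s_c$ is a section of $\PP(N_-)\PP(N_+)\mathcal Q$ for a line bundle $\mathcal Q$ on $C_m$.

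Fix $A_-$ and $A_+$. By \eqref{line}, the line bundle of $s_c$ becomes $W_m(A_-A_+\Lambda c^{-1})$, and $\PP(N_\pm)$ becomes $F_m(A_\pm)$. Hence $\mathcal Q=W_m(\Lambda c^{-1})$, and $s_c$ defines a map $\VV(N_-)\ot\VV(N_+)\to W_m(\Lambda c^{-1})$.

By a count of ranks, it suffices to show that the $s_c$ are linearly independent for each fixed $D$. Let $J[2]$ be the group of 2-torsion line bundles and $e$ its Weil pairing. The theta group of $\PP(N_-)\boxtimes\PP(N_+)$ is an extension of $J[2]\times J[2]$ with commutator $e\times e$. The divisor of $s_c$ is invariant under all translations $(\eta,\eta)$, so $s_c$ is an eigenvector for their lifts. Translation by $(\eta',0)$ takes $s_c$ to a multiple of $s_{c\eta'}$, and multiplies its eigencharacter by $e(\cdot,\eta')$. The non-zero sections $s_c$ therefore have distinct eigencharacters.
\end{proof}

\section{Diagonal filtrations}

Let $E_1,E_2$ be the universal bundles on $C\times\B\times\B$. As both have determinant $\Lambda$, the bundle $\HH=E_1^\vee\ot E_2$ carries a quadratic form $\det\colon\HH\to\OO$. Consider the perfect complexes
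\[P=\RG(C,\HH)^\vee,\qquad Q=\RG(C,\OO)^\vee\]
on $\B\times\B$. Cup product and the quadratic form give, by duality, a map $Q\to\Sym^2P$. Give $P$ degree 1 and $Q$ degree 2, and let $\G_m$ be the part of degree $m$ of the Koszul complex $\Sym(P)\ot_{\Sym(Q)}\OO$. All tensor products here are derived. Thus $\G_m$ is a finite iterated extension of the complexes
\begin{equation}\label{pieces}
\Sym^{m-2j}P\ot\ext^jQ\,[j].
\end{equation}
Let $\Delta\colon\B\to\B\times\B$ be the diagonal, which is an affine morphism, and set
\[\tau_m=\omega_{C_m}W_m(\OO)^{-1}W_m(\Lambda)^{-1}.\]

\begin{theo}\label{diag}
{\rm(a)} The sheaf $\Delta_*\OO$ is the homotopy colimit of a sequence $\OO=\A_0\to\A_1\to\cdots$, in which $\A_0\to\Delta_*\OO$ is the natural map and $\A_{m-1}\to\A_m$ has cone $\G_m$.

{\rm(b)} $\G_m\cong\RG\big(C_m,\,W_m(E_1)\ot W_m(E_2)\ot\tau_m\big)[m]$.
\end{theo}

\begin{proof}
(a) Since $C$ has no coherent $H^2$, the derived moduli stack of bundles with determinant $\Lambda$ is smooth, and so equals $\B$; see \cite{TV} for the formalism. Its diagonal is the derived scheme of maps $\varphi\colon E_1\to E_2$ with $\det\varphi=1$. The derived schemes of sections of $\HH$ and $\OO$ along $C$ are $\Spec\Sym(P)$ and $\Spec\Sym(Q)$. Consequently
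\[\Delta_*\OO=\Sym(P)\ot_{\Sym(Q)}\OO,\]
where this time $Q\to\OO$ is evaluation on the section $1$.

Introduce a variable $t$ of degree 1, and form the graded algebra $\A=\Sym(P)\ot_{\Sym(Q)}\OO[t]$ using evaluation on $t^2$. Then $\A/(t)=\bigoplus\G_m$, while $\A/(t-1)=\Delta_*\OO$ is the colimit of the maps $t\colon\A_{m-1}\to\A_m$.

(b) Give sheaves on $\coprod_mC_m$, relative to $\B\times\B$, the product $*$ defined by external product and direct image under addition of divisors. It is exact on sheaves flat over $\B\times\B$, and $\RG$ is a symmetric monoidal functor for it by the K\"unneth formula. The $m$th symmetric power of $\HH$ for this product is $F_m(\HH)$. Let $\delta\cong C$ be the diagonal in $C_2$. Restriction to $\delta$ followed by the polar form of $\det$ gives $F_2(\HH)\to\OO_\delta$, and $\RG$ of this map is dual to $Q\to\Sym^2P$. Hence $\G_m^\vee$ is $\RG$ of the following complex of sheaves on $C_m$, in which exterior powers are taken for $*$:
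\begin{equation}\label{kos}
F_m(\HH)\longrightarrow F_{m-2}(\HH)*\OO_\delta\longrightarrow
F_{m-4}(\HH)*\ext^2\OO_\delta\longrightarrow\cdots
\end{equation}

We claim that \eqref{kos} is exact except at the first term. This can be checked over a point of $\B\times\B$ and after completion along a divisor of $C$. We may therefore replace $C$ by $\Spec\C[z]$ and $E_1,E_2$ by trivial bundles. After summing over $m$, the graded dual of the complex of global sections is the Koszul complex of the polynomials $q_0,q_1,\ldots$ defined by
\[\det\Big(\sum_{i\ge0}\varphi_iz^i\Big)=\sum_{i\ge0}q_iz^i,\]
where the $\varphi_i$ are generic $2\times2$ matrices. Let $X_i\subset\mathbb A^{4i+4}$ be the zero set of $q_0,\ldots,q_i$, and let $X_{-1}$ be a point. Where $\varphi_0\ne0$, the scheme $X_i$ is smooth of dimension $3i+3$. For $i\ge1$, the part where $\varphi_0=0$ is $X_{i-2}\times\mathbb A^4$, of dimension $3i+1$ by induction. So the $q_i$ form a regular sequence, and the claim follows.

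The product map $F_m(E_1^\vee)\ot F_m(E_2)\to F_m(\HH)$ is an isomorphism over reduced divisors. Its image lies in the kernel of \eqref{kos}, because the polar form of $\det$ is the projection $\HH\ot\HH\to\ext^2E_1^\vee\ot\ext^2E_2$. The source is locally free and the kernel is torsion-free, so equality need only be checked in codimension one, that is, for $m=2$. With $w=z_1-z_2$, we have locally $F_2(V)=\Sym^2V\oplus w\ext^2V$. The cokernel of the product map is then $(\ext^2E_1^\vee\ot\ext^2E_2)/(w^2)=\OO_\delta$, as required. Thus
\[\G_m^\vee\cong\RG\big(C_m,F_m(E_1^\vee)\ot F_m(E_2)\big).\]
Serre duality, \eqref{dual} and $E_2^\vee\cong E_2\ot\Lambda^{-1}$ now give (b).
\end{proof}

Theorem \ref{diag} is a global version, for $SL_2$, of the Peter--Weyl theorem for current groups of Feigin, Khoroshkin and Makedonskyi \cite{FKM}. The regularity of the sequence $q_i$ is a special case of Musta\c t\u a's theorem on jet schemes \cite{Ms}.\medbreak

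Since $\B$ is not quasi-compact, its cohomology need not commute with the colimit in Theorem \ref{diag}. We shall find one quasi-compact open substack that serves for all $m$.

For odd $\mu\ge-1$, let $U_\mu\subset\B$ be the open substack on which every line subbundle $A\subset E$ has $2\deg A-\deg\Lambda\le\mu$. Thus $U_{-1}$ is the stable locus. These stacks are of finite type over $\C$ with affine stabilizers, so their quasi-coherent cohomology commutes with colimits and satisfies base change and the K\"unneth formula \cite{DG}. For $\mu\ge1$, the stratum $Z_\mu=U_\mu\setminus U_{\mu-2}$ consists of extensions $0\to A\to E\to A'\to0$ with $\deg A-\deg A'=\mu$.

The complement of $U_{\mu-2}^k$ in $U_\mu^k$ is a union of strata $Z_{\mu,I}$, where $I$ is the non-empty set of indices $a$ with $E_a\in Z_\mu$. Call a point of $Z_{\mu,I}$ \emph{split} if $E_a=A_a\oplus A'_a$ for all $a\in I$. At such a point, let $\mathbb G_m$ act with weight $1$ on each $A_a$, with weight $-1$ on each $A'_a$, and trivially on the remaining bundles. Then $\lambda(E_a)$ has weight $-\mu$ for $a\in I$. The normal space $\nu=\bigoplus_{a\in I}H^1(A_a^{-1}A'_a)$ has weight $-2$ and dimension $|I|(\mu+g-1)$. We use the quantization theorem in the following form.

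\begin{lemma}[{\cite[\S2]{T2}, \cite[\S3]{HL}}]\label{wt}
Let $\mathcal F$ be a perfect complex on $U_\mu^k$. If all weights of $\mathcal F\ot\det\nu$ at split points are negative, then restriction $\RG(U_\mu^k,\mathcal F)\to\RG(U_{\mu-2}^k,\mathcal F)$ is an isomorphism. The same holds for direct images to an auxiliary parameter variety.
\end{lemma}

\noindent To recall the reason, the cohomology with supports in a stratum is filtered by the cohomology of $\mathcal F\ot\det\nu\ot\Sym^j\nu$ on that stratum. The stratum fibres over its split locus, with fibres the linear stacks of extensions. These have weight $2$, so the direct image only lowers weights, and no invariants remain.

Put $U=U_{2g-3}$. For a sequence $\mm=(m_1,\ldots,m_{k-1})$ of non-negative integers, set $m_0=m_k=0$ and
\[\Phi(\mm)=\RG\Big(U^k,\ L^{\boxtimes k}\ot
\bigotimes_{a=1}^{k-1}\G_{m_a}(E_a,E_{a+1})\Big).\]
Let $C_\mm=\prod_aC_{m_a}$, with universal divisors $D_a$, where $D_0=D_k=0$.

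\begin{prop}\label{phi}
For every $\mm$,
\[\Phi(\mm)\cong\RG\Big(C_\mm,\ \bigotimes_{a=1}^k\VV(\Lambda(-D_{a-1}-D_a))
\ot\bigotimes_{a=1}^{k-1}\tau_{m_a}\Big)[\dim C_\mm].\]
\end{prop}

\begin{proof}
We first show that $U$ can be replaced by any larger $U_\mu$. Consider a split point of $Z_{\mu,I}$, and the part of $E_a^\vee\ot E_{a+1}$ of negative weight.

If $a$ and $a+1$ both lie in $I$, this part is $A_a^{-1}A'_{a+1}$. It has weight $-2$, with $h^0=0$ and $h^1=\mu+g-1$. If just one of them lies in $I$, it is isomorphic to $A^{-1}\ot E$, where $A$ is the destabilizing subbundle of one bundle and $E\in U_{\mu-2}$ is the other. It has weight $-1$, with $h^0=0$ and $h^1=\mu+2g-2$. If neither lies in $I$, it is zero.

The fibre of $\Sym(P)$ is the symmetric algebra on $H^0(\HH)^\vee$ times the exterior algebra on $H^1(\HH)^\vee$, and $Q$ has weight zero. By \eqref{pieces}, the weights of $\G_m(E_a,E_{a+1})$ in the three cases are at most $2(\mu+g-1)$, $\mu+2g-2$ and $0$, whatever the value of $m$. A maximal run of $s$ consecutive elements of $I$ therefore contributes at most
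\[-s\mu-2s(\mu+g-1)+2(s-1)(\mu+g-1)+2(\mu+2g-2)=2g-2-s\mu\]
to the weights in Lemma \ref{wt}. This is negative for $\mu\ge2g-1$, as required.

Now fix $\mm$, and take $\mu$ larger than $2g-3$ and every $m_{a-1}+m_a$. The weights of $L\ot W_{m_{a-1}}(E)\ot W_{m_a}(E)$ are negative on all strata of $\B$ outside $U_\mu$. By Lemma \ref{wt}, its direct image from $U_\mu$ equals its direct image from $\B$, which is given by Proposition \ref{vertex}. The formula follows from Theorem \ref{diag}(b) and the K\"unneth formula.
\end{proof}

\section{Linear syzygies}

We can now state the main result.

\begin{theo}\label{main}
For every smooth projective complex curve $C$ of genus $g\ge2$ and every line bundle $\Lambda$ of odd degree, the ring $R=\bigoplus_{n\ge0}H^0(M,\Theta^n)$ is Koszul.
\end{theo}

\begin{corol}\label{cor}
{\rm(a)} The linear system $|\Theta|$ embeds $M$ as a projectively normal variety whose ideal is generated by quadrics.

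{\rm(b)} $\Tor_p^{\Sym R_1}(R,\C)_n=0$ for $n>2p$.

{\rm(c)} For $j\ge2$, the line bundle $\Theta^j$ has the Green--Lazarsfeld property $N_{j+1}$.
\end{corol}

\noindent Part (a) is the vanishing of $\Tor_1^R$ and $\Tor_2^R$ off the diagonal. Parts (b) and (c) hold for every commutative Koszul algebra in characteristic zero, by \cite{ACI} and \cite{BCR} respectively. For example, when $g=3$ the Verlinde formula gives $\dim R_1=28$ and $\dim R_2=265$, so the ideal of $M\subset\mathbb P^{27}$ is always minimally generated by $141$ quadrics. For hyperelliptic $C$, the space $M$ is the variety of $(g-2)$-planes on a smooth intersection of two quadrics in $\mathbb P^{2g+1}$ \cite{DR}, and $R$ is the full section ring of its Pl\"ucker bundle.

The proof of the theorem needs two dimension estimates. The first adapts the isotropy argument used by Mumford for theta characteristics \cite{Mu2}. Let us call an effective divisor $D$ \emph{exceptional} if $D+2B$ is a canonical divisor for some $B\ge0$. This is a closed condition on $D$.

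\begin{lemma}\label{half}
For any fixed divisor $G\ge0$, the set of $D\in C_m$ such that $G+D$ is exceptional has dimension at most $m/2$.
\end{lemma}

\begin{proof}
Let $X$ be an irreducible component of the variety of pairs $(D,B)$ with $G+D+2B\in|K|$. If every $D$ on $X$ meets $G$, then they all contain the same point of $G$. We transfer this point from $D$ to $G$ and use induction on $m$. So let $(D,B)$ be a general point of $X$ with $D$ disjoint from $G$, and let $\omega$ be a differential with divisor $G+D+2B$.

The map $X\to|K|$ is finite, so its differential at $(D,B)$ is injective. Any derivative of $\omega$ along $X$ vanishes on $G+B$, whence
\[\dim X\le h^0(K(-G-B))-1=h^0(\OO(D+B))-1.\]
Since $X$ contains $\{D\}\times|B|$, its image in $C_m$ has dimension at most $h^0(\OO(D+B))-h^0(\OO(B))$. This is the dimension of the image of $H^0(\OO(D+B))$ in the $m$-dimensional space $H^0(\OO(D+B)/\OO(B))$. On the latter space the symmetric form
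\[(f,f')\longmapsto\sum_{x\in\operatorname{Supp}D}\operatorname{Res}_x(ff'\omega)\]
is well defined and non-degenerate, because $D$ and $G$ are disjoint. For global sections $f,f'$, the differential $ff'\omega$ has poles only on $D$. The image is therefore isotropic by the residue theorem.
\end{proof}

Let $k=2n$, and let $\mm$ be a sequence with
\begin{equation}\label{adm}
m_0=m_k=0,\qquad m_a>0\ \text{ for }0<a<k,\qquad m_a\equiv a\pmod2.
\end{equation}
Call $a$ a \emph{peak} if $m_a$ exceeds both $m_{a-1}$ and $m_{a+1}$. Neighbouring terms are distinct, so there is at least one peak, and no two peaks are adjacent. Let $Y$ be the product of the $C_{m_b}$ for which $b$ is not a peak. Let $\Sigma\subset Y$ be the closed set on which $D_{a-1}+D_{a+1}$ is exceptional for every peak $a$.

\begin{lemma}\label{codim}
$\dim\Sigma\le\dim Y-(n-1)$.
\end{lemma}

\begin{proof}
Divide the peaks into maximal progressions $b+1,b+3,\ldots,b+2t-1$. The conditions imposed by one progression involve only $D_b,D_{b+2},\ldots,D_{b+2t}$, and different progressions involve disjoint sets of these variables.

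Apply Lemma \ref{half} first to $D_b+D_{b+2}$ with $G=0$. Then apply it successively to $D_{b+2i}$ with $G=D_{b+2i-2}$, for $i=2,\ldots,t$. The conditions of the progression have codimension
\begin{equation}\label{gamma}
\gamma\ \ge\ \frac{m_b+m_{b+2}}2+\sum_{i=2}^t\Big\lceil\frac{m_{b+2i}}2\Big\rceil
\ \ge\ \frac{m_b+m_{b+2t}}2+t-1.
\end{equation}
The second inequality is an equality for $t=1$. For $t\ge2$, the integers $m_{b+2i}$ all have the same parity. If they are even, each of the $t-1$ interior ones is at least $2$. If they are odd, the term $m_{b+2}/2$ and the rounding of the last term supply at least $\frac12$ each, and the other $t-2$ interior terms supply at least $1$ each.

Before the first peak the sequence increases strictly from $0$, so the first progression has $b\le m_b$. Similarly the last one has $k-(b+2t)\le m_{b+2t}$. Between the end $e=b+2t$ of one progression and the start $b'>e$ of the next there is no peak. There the sequence decreases strictly and then increases strictly, either part being possibly empty, and it stays positive. Hence $b'-e\le m_e+m_{b'}-2$. If there are $r$ progressions, adding these lengths and using \eqref{gamma} gives
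\[2n\ \le\ \sum(2t+m_b+m_{b+2t})-2(r-1)\ \le\ 2\sum\gamma+2.\qedhere\]
\end{proof}

\begin{prop}\label{van}
If $\mm$ satisfies \eqref{adm}, then $H^i(\Phi(\mm))=0$ for $i>1-n$.
\end{prop}

\begin{proof}
Push the vector bundle of Proposition \ref{phi} forward along $C_\mm\to Y$, and shift by the relative dimension. This gives a perfect complex $\Psi$ on $Y$, with cohomology sheaves in degrees at most $0$, such that $\Phi(\mm)=\RG(Y,\Psi)[\dim Y]$.

The variable $D_a$ occurs only in $\tau_{m_a}$ and in two of the factors $\VV$. Distinct peaks involve distinct factors. We also have $W_m(\Lambda c^{-1})\,\tau_m\cong\omega_{C_m}W_m(c)^{-1}$. Hence Proposition \ref{split}, Serre duality and \eqref{line} show that the derived fibre of $\Psi$ at a point of $Y$ is the tensor product of a vector space with
\begin{equation}\label{fibre}
\bigotimes_{\text{peaks }a}\ \
\bigoplus_{c^2\cong K(D_{a-1}+D_{a+1})}\big(\ext^{m_a}\RG(C,c)\big)^\vee.
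\end{equation}
At a peak, $\chi(c)=\frac12(m_{a-1}+m_{a+1})<m_a$. The summand for $c$ therefore vanishes unless $H^1(C,c)\ne0$. In that case $Kc^{-1}\cong\OO(B)$ with $B\ge0$, and $D_{a-1}+D_{a+1}+2B$ is canonical.

It follows that the cohomology sheaves of $\Psi$ are supported on $\Sigma$. Thus $H^i(\Phi(\mm))=0$ for $i>\dim\Sigma-\dim Y$, and Lemma \ref{codim} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We express the bar complex through partial diagonals, as was done for Schubert varieties in \cite{IM,Bz}. For $j\ge1$, Lemma \ref{wt} and Kodaira vanishing give
\begin{equation}\label{Rj}
\RG(U,L^{2j})=\RG(M,\Theta^j)=R_j.
\end{equation}
Fix $n\ge1$ and put $k=2n$. Let $\mathcal D_a$ be the pullback of $\Delta_*\OO$ to $U^k$ from the factors $a$ and $a+1$, and let $\mathcal C_a$ be the cone of $\OO\to\mathcal D_a$. Consider
\[\Xi_n=\RG\Big(U^k,\ L^{\boxtimes k}\ot
\bigotimes_{a\text{ odd}}\mathcal D_a\ot
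\bigotimes_{a\text{ even}}\mathcal C_a\Big),\qquad 0<a<k.\]

Expanding the $n-1$ cones writes $\Xi_n$ as the total complex of a cube, whose vertices correspond to ordered partitions $n=n_1+\cdots+n_p$. At each vertex, the product of the relevant $\mathcal D_a$ is the direct image of $\OO$ under a partial diagonal $U^p\to U^k$. By \eqref{Rj}, this vertex contributes $R_{n_1}\ot\cdots\ot R_{n_p}$, placed in degree $1-p$. The edges of the cube multiply adjacent factors. So $\Xi_n$ is the part of degree $n$ of the reduced bar complex of $R$, and
\[H^{1-p}(\Xi_n)\cong\Tor_p^R(\C,\C)_n.\]
In particular this group is zero for $p>n$.

On the other hand, Theorem \ref{diag}(a) expresses $\mathcal D_a$ as the colimit of the $\A_m$, and $\mathcal C_a$ as the colimit of the cones of $\A_0\to\A_m$. Cohomology on $U^k$ commutes with colimits. Hence $\Xi_n$ is a filtered colimit of finite iterated extensions of complexes $\Phi(\mm)$, where $m_a>0$ for every even $a$ with $0<a<k$.

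By Theorem \ref{one} and Proposition \ref{phi}, $\Phi(\mm)$ vanishes unless every $\Lambda(-D_{a-1}-D_a)$ has even degree. As $\deg\Lambda$ is odd and $m_0=0$, this forces $m_a\equiv a\pmod2$. All the surviving sequences therefore satisfy \eqref{adm}. Proposition \ref{van} now gives $H^i(\Xi_n)=0$ for $i>1-n$, that is, $\Tor_p^R(\C,\C)_n=0$ for $p<n$.
\end{proof}

When $n=1$, the line bundles $c$ in \eqref{fibre} are the theta characteristics of $C$, and only the effective ones contribute. This agrees with the role of the odd theta characteristics in Beauville's description of $R_1$ \cite{B2}. For larger $n$, their place is taken by the special square roots of $K(D_{a-1}+D_{a+1})$.

\begin{thebibliography}{FKM}

\bibitem[Ab]{Ab} T.~Abe, Projective normality of the moduli space of rank 2 vector bundles on a generic curve, Trans. Amer. Math. Soc. 362 (2010), 477--490.

\bibitem[ACI]{ACI} L.~Avramov, A.~Conca, S.~Iyengar, Free resolutions over commutative Koszul algebras, Math. Res. Lett. 17 (2010), 197--210.

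\bibitem[B1]{B1} A.~Beauville, Fibr\'es de rang 2 sur une courbe, fibr\'e d\'eterminant et fonctions th\^eta, Bull. Soc. Math. France 116 (1988), 431--448.

\bibitem[B2]{B2} A.~Beauville, Fibr\'es de rang deux sur une courbe, fibr\'e d\'eterminant et fonctions th\^eta II, Bull. Soc. Math. France 119 (1991), 259--291.

\bibitem[Bz]{Bz} R.~Bezrukavnikov, Koszul property and Frobenius splitting of Schubert varieties, arXiv:alg-geom/9502021.

\bibitem[BV]{BV} S.~Brivio, A.~Verra, On the theta divisor of $SU(2,1)$, arXiv:alg-geom/9711017.

\bibitem[BCR]{BCR} W.~Bruns, A.~Conca, T.~R\"omer, Koszul homology and syzygies of Veronese subalgebras, Math. Ann. 351 (2011), 761--779.

\bibitem[De]{De} P.~Deligne, Le d\'eterminant de la cohomologie, Contemp. Math. 67 (1987), 93--177.

\bibitem[DR]{DR} U.~V.~Desale, S.~Ramanan, Classification of vector bundles of rank 2 on hyperelliptic curves, Invent. Math. 38 (1976), 161--185.

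\bibitem[DG]{DG} V.~Drinfeld, D.~Gaitsgory, On some finiteness questions for algebraic stacks, Geom. Funct. Anal. 23 (2013), 149--294.

\bibitem[FS]{FS} B.~Feigin, A.~Stoyanovsky, Quasi-particles models for the representations of Lie algebras and geometry of flag manifold, arXiv:hep-th/9308079.

\bibitem[FKM]{FKM} E.~Feigin, A.~Khoroshkin, I.~Makedonskyi, Peter--Weyl, Howe and Schur--Weyl theorems for current groups, arXiv:1906.03290.

\bibitem[HL]{HL} D.~Halpern-Leistner, The derived category of a GIT quotient, J. Amer. Math. Soc. 28 (2015), 871--912.

\bibitem[IM]{IM} S.~P.~Inamdar, V.~B.~Mehta, Frobenius splitting of Schubert varieties and linear syzygies, Amer. J. Math. 116 (1994), 1569--1586.

\bibitem[Ke]{Ke} G.~Kempf, Projective coordinate rings of abelian varieties, in \emph{Algebraic Analysis, Geometry and Number Theory}, Johns Hopkins Univ. Press, 1989.

\bibitem[M1]{M1} C.~Manon, Coordinate rings for the moduli stack of $SL_2(\C)$ quasi-parabolic principal bundles on a curve and toric fiber products, J. Algebra 365 (2012), 163--183.

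\bibitem[M2]{M2} C.~Manon, Bounds on generators and relations for the algebra of $SL_2(\C)$ conformal blocks, arXiv:1211.1580.

\bibitem[MN]{MN} A.~Marian, A.~Negu\c t, Derived categories of Quot schemes on smooth curves and tautological bundles, preprint, 2024.

\bibitem[Mu1]{Mu1} D.~Mumford, On the equations defining abelian varieties I, Invent. Math. 1 (1966), 287--354.

\bibitem[Mu2]{Mu2} D.~Mumford, Theta characteristics of an algebraic curve, Ann. Sci. \'Ecole Norm. Sup. 4 (1971), 181--192.

\bibitem[Ms]{Ms} M.~Musta\c t\u a, Jet schemes of locally complete intersection canonical singularities, Invent. Math. 145 (2001), 397--424.

\bibitem[Ne]{Ne} P.~E.~Newstead, Stable bundles of rank 2 and odd degree over a curve of genus 2, Topology 7 (1968), 205--215.

\bibitem[OP]{OP} W.~Oxbury, C.~Pauly, $SU(2)$-Verlinde spaces as theta spaces on Pryms, Internat. J. Math. 7 (1996), 393--410.

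\bibitem[Ra]{Ra} S.~Ramanan, The moduli spaces of vector bundles over an algebraic curve, Math. Ann. 200 (1973), 69--84.

\bibitem[T1]{T1} C.~Teleman, Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve, Invent. Math. 134 (1998), 1--57.

\bibitem[T2]{T2} C.~Teleman, The quantization conjecture revisited, Ann. of Math. 152 (2000), 1--43.

\bibitem[TT]{TT} J.~Tevelev, S.~Torres, The BGMN conjecture via stable pairs, Duke Math. J. 173 (2024).

\bibitem[TV]{TV} B.~To\"en, G.~Vezzosi, Homotopical algebraic geometry II: geometric stacks and applications, Mem. Amer. Math. Soc. 193 (2008).

\bibitem[Xu]{Xu} K.~Xu, Moduli of bundles and semiorthogonal decomposition, arXiv:2512.19948.

\bibitem[XY]{XY} K.~Xu, S.-T.~Yau, Semiorthogonal decomposition of $D^b(\mathrm{Bun}_2^L)$, arXiv:2108.13353.

\end{thebibliography}

\end{document}
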